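\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cc}{\mathcal C}
\newcommand{\cg}{\mathcal G}
\newcommand{\cq}{\mathcal Q}
\newcommand{\id}{\textnormal{Id}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\supp}{Supp}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\flux}{Flux}
\DeclareMathOperator{\Ham}{Ham}

\begin{document}

\title{Non-smoothable topological symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In all large dimensions, we construct a symplectic homeomorphism that is supported in a tube and transports volume along it. It follows that every closed symplectic manifold of large dimension carries uncountably many topological symplectic structures that are not equivalent to any smooth one, and that being a $\cc^0$-limit of symplectic maps is not a local property.
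\end{abstract}

\section{Introduction}

The Eliashberg--Gromov theorem makes it meaningful to do symplectic geometry with homeomorphisms. Following Buhovsky and Opshtein \cite{BO16}, call a homeomorphism between symplectic manifolds {\it symplectic} if it is a limit, uniformly on compact sets, of symplectic embeddings of open sets that exhaust the source. Call it {\it locally symplectic} if it is symplectic near each point. A {\it topological symplectic manifold} is a manifold with an atlas whose transition maps are locally symplectic (see \cite{Hu}). It has a volume, because these maps preserve the Lebesgue measure. It is {\it smoothable} if it admits a locally symplectic homeomorphism onto a smooth symplectic manifold.

The basic question about this definition is whether it produces anything new. Symplectic homeomorphisms are rigid along coisotropic submanifolds \cite{HLS}, while quantitative $h$-principles show that they are flexible along submanifolds of high codimension \cite{BO16,BO22,BHS18}. For the manifolds themselves, the evidence has pointed to rigidity. Cristofaro-Gardiner and Zhang \cite{CZ} proved that topological symplectic $4$-manifolds carry canonical bi-Lipschitz structures. Joksimovi\'c \cite{Jo} proved that $[\om]^n\neq0$ on closed Lipschitz symplectic manifolds. To our knowledge, no non-smoothable topological symplectic manifold was known.

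We construct such manifolds here. They come from a homeomorphism that violates Stokes' formula. Let $v$ be the last coordinate of $\R^{2n}$, $n\geq2$. If a volume preserving homeomorphism $\Theta$ has bounded displacement and is supported in a tube $B^{2n-1}\times\R$, put
$$
\flux\Theta:=\vol\{v<0\leq v\circ\Theta\}-\vol\{v\circ\Theta<0\leq v\}.
$$
For a symplectic diffeomorphism, this number is proportional to $\int_{\{v=0\}}(\Theta^*\Lambda-\Lambda)\wedge\om^{n-1}$, where $d\Lambda=\om$, so it vanishes.

\begin{thm}\label{thm:pump}
There is an integer $n_0$ such that for every $n\geq n_0$, some homeomorphism $\Theta$ of $\R^{2n}$ is a uniform limit of symplectic diffeomorphisms, is supported in a tube $B^{2n-1}\times\R$, commutes with the translation $v\mapsto v+1$, and has $\flux\Theta\neq0$. It fixes the axis of the tube and restricts to a symplectic diffeomorphism of the complement of this axis.
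\end{thm}

We say that a topological symplectic manifold of dimension at least $4$ is {\it smooth outside a finite set} if the complement of this set is equipped with a smooth symplectic subatlas. The class of the resulting symplectic form extends uniquely to the whole manifold. Our main result is that this class does not constrain the volume.

\begin{thm}\label{thm:main}
Let $(M,\om)$ be a closed connected symplectic manifold of dimension $2n\geq2n_0$.
\begin{itemize}
\item[a)] For every $V>0$, $M$ carries a topological symplectic structure, smooth outside a finite set, with class $[\om]$ and volume $V$.
\item[b)] If $V\neq\frac1{n!}\int_M\om^n$, this structure is not smoothable.
\item[c)] A blow-up of $M$ at finitely many points carries a topological symplectic structure, smooth outside a finite set, whose class has vanishing $n$-th power.
\end{itemize}
\end{thm}

By c), the classical argument against symplectic structures on spheres fails for topological symplectic manifolds. This does not settle Hofer's question on spheres (see \cite{Jo}), since the manifolds underlying our examples also carry smooth symplectic forms. Smoothings also fail to be unique, and the local and global definitions of a symplectic homeomorphism differ:

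\begin{thm}\label{thm:local}
Let $n\geq n_0$.
\begin{itemize}
\item[a)] There is a locally symplectic homeomorphism between two bounded domains of $\R^{2n}$ that are not symplectomorphic.
\item[b)] There is a locally symplectic homeomorphism of the standard torus $\R^{2n}/\Z^{2n}$ that is not a uniform limit of symplectic diffeomorphisms.
\end{itemize}
\end{thm}

The proof concentrates the Calabi invariant of a Hamiltonian flow at a point, through a sequence of steps of summable cost. High dimension enters as follows. If a map of a surface is a product of $q$ commutators, then so is the product of any number of copies of it, acting on a power of the surface. The Hamiltonian grows with the number of copies and the cost does not. The resulting value of $n_0$ is not explicit.

Several ingredients are borrowed. We use Banyaga's perfectness theorem \cite{Ba}, and the commutator identity and the partial order of Eliashberg and Polterovich \cite{EP93,EP00}. The relation between one-sided Hofer norms and symplectic fibrations is classical \cite{Po,Mc}. A Hamiltonian inequality and a commutator are used to redistribute volume in \cite{OAI}. The trick of cutting off $\psi\times\psi^{-1}$ comes from \cite{BHS21}. Finally, theorem \ref{thm:pump} should be contrasted with the topological invariance of helicity in dimension $3$, proved by Edtmair and Seyfaddini \cite{ES}, whose work also gives an obstruction to smoothing three-dimensional $\cc^0$ Hamiltonian structures.

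Section \ref{sec:conc} contains the quantitative statement, proposition \ref{prop:conc}. The three theorems are deduced from it in section \ref{sec:appl}.

\paragraph{Conventions and Notations}
\begin{itemize}
\item The Hamiltonian vector field of $F$ is given by $\iota_{X_F}\om=dF$, and $\exp F$ is its time-one map. Two functions {\it commute} if their Poisson bracket vanishes.
\item In section \ref{sec:conc}, functions on open manifolds have compact support, uniformly in all parameters.
\item $T:=\R^2/\Z^2$ has area $1$, and a point of $T^k$ is written $(z_1,\dots,z_k)$. For a function $f$ on $T$, we put $\Sigma f:=\sum_if(z_i)$.
\item $[A,B]:=ABA^{-1}B^{-1}$, and $(F\otimes G)(x,y):=F(x)G(y)$.
\end{itemize}

\section{Concentration of the Calabi invariant}\label{sec:conc}

\subsection{A one-sided distance between Hamiltonian paths}

If $X$ is a convex open subset of $\R^{2m}$, let $G(X):=\Ham_c(X)$. If $X=T^k$, let $\pi:P\to T^k$ be a circle bundle with a connection form $\zeta$ such that $d\zeta=\pi^*\om$, and let $G(X)$ be the identity component of the group of diffeomorphisms of $P$ that preserve $\zeta$. In both cases $G(X)$ acts on $X$, smooth paths from the identity correspond bijectively to time-dependent Hamiltonians on $X$, and the usual formulas for products and conjugates hold. The only role of $P$ is to keep track of additive constants.

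Let $\cg(X)$ be the group of smooth paths $g=(g_\lambda)_{\lambda\in[0,1]}$ in $G(X)$ with $g_0=\id$, under pointwise multiplication. We identify a function $F$ with the path $(\exp\lambda F)$. The product of commuting functions in $\cg(X)$ is then their sum. A {\it deformation} is a smooth family $(g^s)_{s\in[0,1]}$ in $\cg(X)$. Its {\it generator} is the Hamiltonian $K^s(\lambda,\cdot)$ of $s\mapsto g^s_\lambda$, which vanishes for $\lambda=0$. Define
$$
\delta(f,g):=\inf\,\sup(-K),\qquad d(f,g):=\delta(f,g)+\delta(g,f),
$$
where the infimum is over the deformations from $f$ to $g$. Thus only the negative part of the generator has a cost.

\begin{lemma}\label{le:basic}
\begin{itemize}
\item[a)] $\delta$ is bi-invariant and satisfies the triangle inequality. Hence $\delta(ff',gg')\leq\delta(f,g)+\delta(f',g')$.
\item[b)] If $F_\lambda,F'_\lambda$ are smooth families of functions that vanish for $\lambda=0$, then $\delta\big((\exp F_\lambda),(\exp F'_\lambda)\big)\leq\sup(F_\lambda-F'_\lambda)$.
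\item[c)] If the Hamiltonians of the paths $f,g$ differ by at most $c$, then $d(f,g)\leq2c$.
\item[d)] $\delta(NF,NF')\leq\lceil N\rceil\,\delta(F,F')$ for functions $F,F'$ and $N>0$.
\item[e)] If a function $F$ and a Hamiltonian generating $B\in G(X)$ are supported in a set displaced by $\exp S$, then $d(F\circ B,F)\leq8\sup|S|$.
\end{itemize}
\end{lemma}
\begin{proof}
Bi-invariance is clear. If $g^s$ goes from $f$ to $g$ and $h^s$ from $g$ to $h$, then $g^sg^{-1}h^s$ goes from $f$ to $h$, which gives a). For b), interpolate linearly between $F_\lambda$ and $F'_\lambda$: the generator is an average of values of $F'_\lambda-F_\lambda$. For c), use the deformation $(f^{-1}g)_{s\lambda}$. For d), rescale $\lambda$ if $N\leq1$, and then use a).

If $A,B$ are generated by Hamiltonians supported in a set displaced by $\sigma$, then $\sigma A^{-1}\sigma^{-1}$ commutes with $B$, so
\begin{equation}\label{eq:comm}
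[A,B]=(A\sigma A^{-1})\,\sigma^{-1}\,(B\sigma B^{-1})\,(BA\sigma^{-1}A^{-1}B^{-1}).
\end{equation}
Take $A=\exp\lambda F$ and replace $\sigma$ by $\exp sS$ on the right. We get a deformation from the identity to $[A,B]$, with generator bounded by $4\sup|S|$. Applying this to $B^{-1}$ gives e).
\end{proof}

We will often turn the parameter $\lambda$ into a function on another manifold $X'$. Consider a function $\chi:X'\to[0,1]$, and finitely many functions $r_\nu\geq0$ and maps $p_\nu$ to $X$, defined near $\supp\chi$. For a function $K$ on $[0,1]\times X$ with $K(0,\cdot)=0$, put
$$
\hat K:=\sum_\nu r_\nu\,K(\chi,p_\nu).
$$

\begin{lemma}\label{le:transfer}
Assume that $K\mapsto\hat K$ preserves Poisson brackets. Then there is a homomorphism $g\mapsto\hat g$ from $\cg(X)$ to $\cg(X')$ that takes a function $F$ to $\chi\sum r_\nu F\circ p_\nu$, and satisfies
$$
\delta(\hat f,\hat g)\leq\sup\big(\textstyle\sum r_\nu\big)\,\delta(f,g).
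$$
Each $\hat g_\lambda$ is generated by Hamiltonians of the form $\hat K$, and $\hat g_\lambda=\id$ if $g$ is constant on $[0,\lambda]$.
\end{lemma}
\begin{proof}
Choose a deformation from the identity to $g$, with generator $K^s$. Let $\hat g_\lambda$ be the time-one map of the Hamiltonian $s\mapsto\sum r_\nu K^s(\lambda\chi,p_\nu)$. Rescaling $\lambda$ contracts $\cg(X)$, so two choices are smoothly homotopic with fixed endpoints. The two generators of such a homotopy satisfy the zero curvature equation. This equation involves only derivatives in the two parameters and a Poisson bracket, so it is preserved, and $\hat g$ is well defined. Concatenating deformations shows that $g\mapsto\hat g$ is a homomorphism, and that it transforms the generator of any deformation by the above formula. All the assertions follow.
\end{proof}

The hypothesis holds in the following cases, because $\chi$ and $r_\nu$ commute with all the functions involved.
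\begin{itemize}
\item[(T1)] $X'=Y\times X$ and $\hat K=K(\chi(y),x)$.
\item[(T2)] $X=T$, $X'=T^k$ and $\hat K=4^{-j}\sum_{i\geq2}K(\chi(z_1),2^jz_i)$.
\item[(T3)] $X=T^k$, $X'$ contains an open set $P\times(1,2)\times B$ with the form $d(r\zeta)+\om_B$, where $B$ is a ball, and $\hat K=rK(\chi,\pi)$ for a compactly supported function $\chi$ on $(1,2)\times B$.
\end{itemize}

\subsection{Refining a bump function on a large torus}

A {\it $j$-square} is an open dyadic square of side $2^{-j}$ in $T$. For a function $h$ supported in the $0$-square, we write $h_j(y):=h(2^jy)$ and $\bar h:=\int_Th$. The next statement is the heart of the paper.

\begin{prop}\label{prop:torus}
There are a non-zero function $h:T\to[0,1]$ supported in the $0$-square, an integer $k$ and a constant $C$ such that, in $\cg(T^k)$,
$$
d(\Sigma h_j,\Sigma h_{j+1})\leq C\,2^{-j/4}\qquad\text{for all }j\geq4.
$$
\end{prop}

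We take for $h$ a product of two unimodal bump functions of one variable, with values in $[0,1]$, such that $\bar h\geq\frac12$. Each factor has total variation at most $2$. Hence the oscillation of $h$ on a $p$-square, averaged over all $p$-squares, is at most $2^{2-p}$. We will choose $h$, and then $k$, at the end of the proof. Constants denoted by $C$ may depend on $h$ and $k$, but on nothing else.

Fix a function $S$, supported in the $0$-square, such that $\exp S$ displaces $[\frac14,\frac12]^2$. For $j\geq2$, put $S_j(y):=4^{2-j}S(2^{j-2}y)$. Then $\exp S_j$ displaces the closure of a union $\cq_j$ of $j$-squares, one in each $(j-2)$-square. Sixteen translates of $\cq_j$ partition the set of $j$-squares.

Fix a large integer $J$, and choose successively functions $u_J,u_{J-1},\dots,u_0:T\to[0,1]$ as follows. The function $u_j$ is $2^{-j}$-periodic, is supported in the $j$-squares, and equals $1$ near the supports of $u_{j+1}$, $h_j$ and $S_{j+2}$. Here $u_{J+1}:=0$. Put
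$$
e_j:=u_j-u_{j+1}\geq0,\qquad W_j:=\sum_{l=j-2}^J2^{j-l}e_l\in[0,4].
$$
Note that $u_j=\sum_{l\geq j}e_l$. Near any point, at most one of the $u_j$ is non-constant. Hence all the functions $cu_l$ and $ce_l$, with $c$ constant on each $l$-square, commute with each other.

\begin{lemma}\label{le:average}
Let $2\leq j\leq l\leq J$. Let $c$ be constant on each $l$-square, with mean zero on each $j$-square, and let $H$ be any function of $z_2,\dots,z_k$. Then $d\big((cu_l)(z_1)H,0\big)\leq C4^{-j}$.
\end{lemma}
\begin{proof}
Inside a $j$-square, the support of $u_l$ lies in disjoint closed discs, one in each $l$-square, which are translates of each other. Some Hamiltonian isotopy supported in this $j$-square ends with a map that permutes these discs cyclically, by translations. Let $\rho$ be the product of these maps over all $j$-squares. Since $c$ has zero sum along each cycle, there is a function $b$, constant on each $l$-square, such that $cu_l=(bu_l)\circ\rho-bu_l$. The two terms commute. It remains to apply lemma \ref{le:basic}.e) over each of the sixteen translates of $\cq_j$, with a translate of $S_j$.
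\end{proof}

In the next lemma, $H$ has $k-1$ terms, but $C_0$ does not depend on $k$.

\begin{lemma}\label{le:gain}
There is a constant $C_0$, depending only on $h$, with the following property. Let $4\leq j<J$ and $H:=\sum_{i\geq2}\big(\bar h-h_{j+1}(z_i)\big)$. Then for all $N>0$,
$$
\delta\big(Nu_j(z_1)H,\;C_0NW_j(z_1)\big)\leq C4^{-j}.
$$
\end{lemma}
\begin{proof}
Put $\tau:=4^{-j-1}$ and $R:=16N/\tau$. Let $\chi$ be equal to $u_j$ on $\cq_j$ and to $0$ elsewhere. We regard $u_j$, $\chi$, $S_j$ and $W_j$ as functions of $z_1$. By lemma \ref{le:average}, applied to the $(j-2)$-squares, we may replace $Nu_jH$ by $16N\chi H$.

\medskip
\noindent{\bf Step 1: a product of commutators.} Let $H_0:=\bar h-h$. The universal cover of $\Ham(T)$ is perfect \cite{Ba}, and homotopies in $\Ham(T)$ lift to $G(T)$ by using Hamiltonians of mean zero. So the path $H_0\in\cg(T)$ is homotopic, with fixed endpoints, to a path
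$$
\kappa(x)=\prod_{a=1}^q[\alpha_a(x),\beta_a(x)].
$$
The number $q$ depends only on $h$. We may assume that $\alpha_a,\beta_a$ are defined on $\R$, are equal to the identity for $x\leq\frac12$, and are constant for $x\geq1$. Let
$$
\Pi(x):=\kappa(x)\,\kappa(x-1)\,\kappa(x-2)\cdots.
$$
For $x\in[i,i+1]$ we have $\Pi(x)=\exp(iH_0)\kappa(x-i)$. Thus $x\mapsto\exp(-xH_0)\Pi(x)$, $x\geq0$, is a smooth $1$-periodic contractible loop. Using one fixed based contraction of this loop, we get
$$
d\big(RH_0,(\Pi(R\lambda))\big)\leq C\qquad\text{for all }R>0.
$$
Now apply lemma \ref{le:transfer} in case (T2), with $j+1$ in place of $j$. The image of $RH_0$ is $16N\chi H$. Therefore
\begin{equation}\label{eq:stair}
d\Big(16N\chi H,\;\prod_{0\leq i\leq R}\,\prod_{a=1}^q[A^{i,a},B^{i,a}]\Big)\leq C\tau,
\end{equation}
where $A^{i,a},B^{i,a}$ are the images of the paths $\alpha_a(R\lambda-i)$, $\beta_a(R\lambda-i)$. The maps $A^{i,a}_\lambda,B^{i,a}_\lambda$ are generated by Hamiltonians supported in $\supp\chi$, they do not change $z_1$ at the points where $d\chi=0$, and they are the identity when $R\lambda-i\leq\frac12$.

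\medskip
\noindent{\bf Step 2: an upper bound for one commutator.} Let $m_l$ be the step function whose value on an $l$-square is the value of $S_j$ at its centre, and let $\bar S:=\sum_{l\geq j-2}m_le_l$. We have $S_j=\sum_{l\geq j-2}S_je_l$, and the Lipschitz constant of $S_j$ is a fixed multiple of $2^{-j}$. So $|S_j-\bar S|$ is at most a fixed multiple of $\tau W_j$.

Fix $i,a$, write $A=A^{i,a}_\lambda$ and $B=B^{i,a}_\lambda$, and let $g$ be any word in $A$ and $B$. Where $d\chi=0$, we have $S_j\circ g^{-1}=S_j$. Where $d\chi\neq0$, we have $W_j\geq e_{j-1}+e_j=1$. Hence there is a constant $C_1$, depending only on $S$, such that
\begin{equation}\label{eq:pointwise}
|S_j\circ g^{-1}-\bar S|\leq C_1\tau W_j.
\end{equation}

Let $\vartheta:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[\frac12,\infty)$. Put $\eps_\lambda:=\vartheta(R\lambda-i)$. For every $\lambda$, either $\eps_\lambda=1$ or $A=B=\id$. So \eqref{eq:comm} holds with $\sigma=\exp(\eps_\lambda S_j)$. It writes $[A,B]$ as a product of four maps $\exp(\pm\eps_\lambda S_j\circ g^{-1})$, two of each sign. By \eqref{eq:pointwise} and lemma \ref{le:basic}.b), each of these four paths can be deformed at no cost to
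$$
\exp\big(\eps_\lambda(\pm\bar S+C_1\tau W_j)\big).
$$
The functions $\bar S$ and $W_j$ commute, so the terms $\pm\bar S$ cancel in the product, and
$$
\delta\big([A^{i,a},B^{i,a}],\,(\exp4C_1\tau\eps_\lambda W_j)\big)=0.
$$

\medskip
\noindent{\bf Step 3: conclusion.} Multiply these relations over $i$ and $a$. Since $\tau\sum_i\vartheta(R\lambda-i)\leq16N\lambda+\tau$, lemma \ref{le:basic}.b) and \eqref{eq:stair} give the result with $C_0=64qC_1$.
\end{proof}

The errors in these two lemmas do not decrease with the amplitude of the functions. To handle them, we put
$$
\|F\|:=\sup_{0<N\leq1}N^{-1/2}\,\delta(NF,0).
$$
By lemma \ref{le:basic}, this quantity is monotone in $F$, is subadditive on commuting functions, and is at most $\sup|F|$. Also, $\|\theta F\|\leq\sqrt\theta\,\|F\|$ for $\theta\in[0,1]$. Finally, since $\min(x,y)\leq\sqrt{xy}$,
\begin{equation}\label{eq:gauge}
\text{if }\delta(NF,NF')\leq c\text{ for all }N\leq1,\text{ then }\|F\|\leq\|F'\|+\sqrt{c\,\sup|F-F'|}.
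\end{equation}
Let $a_j:=\|\Sigma e_j\|\leq k$ for $0\leq j\leq J$, and $a_j:=0$ for $j>J$.

\begin{lemma}\label{le:darboux}
Let $\theta_p^+:=\min(1-\bar h,2^{2-p})$ and $\theta^-_p:=\min(1,2^{2-p})$. For $2\leq j\leq J$,
$$
\big\|\pm\Sigma(h_j-\bar hu_j)\big\|\leq\sum_{p\geq0}\sqrt{\theta_p^\pm}\;a_{j+p}+C2^{-j}.
$$
\end{lemma}
\begin{proof}
For $l\geq j$, let $M_l$ be the step function whose value on an $l$-square is the supremum of $\pm h_j$ there, and let $\bar M_l$ be its mean. Then $M_j=\bar M_j$ and $0\leq\bar M_l\mp\bar h\leq\theta^\pm_{l-j}$. Since $h_j=h_ju_j$, summation by parts gives
$$
\pm(h_j-\bar hu_j)\leq\sum_{l\geq j}(M_l\mp\bar h)e_l=\sum_{l\geq j}(\bar M_l\mp\bar h)e_l+\sum_{l>j}c_lu_l,
$$
where $c_l:=(M_l-\bar M_l)-(M_{l-1}-\bar M_{l-1})$. All the terms on the right commute. The function $c_l$ has mean zero on each $j$-square, and $|c_l|\leq C2^{j-l}$. Lemma \ref{le:average}, applied in each variable, and \eqref{eq:gauge} give $\|\Sigma(c_lu_l)\|\leq C2^{-j}2^{(j-l)/2}$. It remains to sum over $l$.
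\end{proof}

\noindent{\it Proof of proposition \ref{prop:torus}:} Let $4\leq j<J$, and put
$$
Z:=\frac1{k-1}\sum_iu_j(z_i)\sum_{i'\neq i}\big(\bar h-h_{j+1}(z_{i'})\big).
$$
Since $u_j\leq1$ and $h\geq0$, we have $Z\geq\bar h\,\Sigma u_j-\Sigma h_{j+1}$. In other words,
\begin{equation}\label{eq:key}
\bar h\,\Sigma e_j\leq Z+\Sigma(h_{j+1}-\bar hu_{j+1}).
\end{equation}
The functions $u_j$, $u_{j+1}$ and $h_{j+1}$ commute pairwise, hence so do all the terms in \eqref{eq:key}. Applying lemma \ref{le:gain} in each variable, we get $\delta\big(NZ,\frac{C_0N}{k-1}\Sigma W_j\big)\leq C4^{-j}$. If $k-1\geq4C_0$, then \eqref{eq:gauge} gives
$$
\|Z\|\leq\sum_{p\geq-2}\sqrt{\frac{C_02^{-p}}{k-1}}\;a_{j+p}+C2^{-j}.
$$
Moreover $a_j\leq2\|\bar h\,\Sigma e_j\|$. So \eqref{eq:key} and lemma \ref{le:darboux} yield
\begin{equation}\label{eq:rec}
a_j\leq\sum_{p\geq-2}b_p\,a_{j+p}+C2^{-j},\qquad b_p:=2\sqrt{\frac{C_02^{-p}}{k-1}}+2\sqrt{\theta^+_{p-1}},
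\end{equation}
where $\theta_p^+:=0$ for $p<0$.

We now make our choices. By dominated convergence, $\sum_p2^{p/4}(\theta^+_{p-1})^{1/2}$ tends to $0$ as $\bar h\to1$. Fix $h$ so that this sum is at most $\frac18$. This determines $C_0$. Then fix $k$ so large that
$$
\sum_{p\geq-2}2^{|p|/4}\,b_p\leq\frac12.
$$
Let $w_j:=2^{-j/4}+2^{(j-J)/4}$, so that $w_{j+p}\leq2^{|p|/4}w_j$, and let $A:=\max_ja_j/w_j$. If the maximum is attained for $j\leq3$ or $j=J$, then $A\leq2k$. Otherwise \eqref{eq:rec} gives $A\leq\frac A2+C$. Hence $a_j\leq Cw_j$, with $C$ independent of $J$.

Lemma \ref{le:darboux} now gives $d(\Sigma h_j,\bar h\,\Sigma u_j)\leq Cw_j$, and likewise for $j+1$. Also $d(\bar h\,\Sigma u_j,\bar h\,\Sigma u_{j+1})\leq a_j$. Therefore $d(\Sigma h_j,\Sigma h_{j+1})\leq Cw_j$, and we conclude by taking $J=2j$.\qed

\subsection{Shrinking the support}

\begin{lemma}\label{le:thin}
Every open ball $B$ of sufficiently large even dimension carries uniformly bounded functions $F_j\geq0$, $j\geq4$, of integral $1$, with the following properties. For any open ball $B'$, in $\cg(B\times B')$:
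\begin{itemize}
\item[a)] $d(F_j\otimes G,F_l\otimes G)\leq C_B\lceil\sup G\rceil\,2^{-j/4}$ if $l\geq j$ and $G\geq0$.
\item[b)] $d(F_j\otimes G,F_j\otimes G')\to0$ as $j\to\infty$, if $\int G=\int G'$.
\end{itemize}
\end{lemma}
\begin{proof}
By rescaling and lemma \ref{le:basic}.d), it is enough to treat one ball in each large dimension. Choose a smooth embedding $x:P\times[1,2]\to\R^m$ and functions $y_i$ with $\sum y_i\,dx_i=r\zeta$. Then $(y,x)$ embeds $\big(P\times[1,2],d(r\zeta)\big)$ symplectically in $\R^{2m}$. The tangent bundle of the source is symplectically trivial, so the normal bundle becomes trivial when we increase $m$. By the symplectic neighbourhood theorem, some ball $B\subset\R^{2m}$ contains an open set as in (T3). Fix a non-zero $\chi$ as in (T3), and put
$$
F_j:=c\,r\chi\cdot(\Sigma h_j)\circ\pi.
$$
The integral of $F_j$ does not depend on $j$, and we choose $c>0$ to make it $1$. Assertion a) follows from proposition \ref{prop:torus}, by (T3), (T1) and lemma \ref{le:basic}.d).

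We turn to b). Using the translates of $\cq_j$ in each variable, write $F_j$ as a sum of $16k$ commuting non-negative functions. The support of each one is displaced by the time-one map of a function bounded by $C4^{-j}$. Indeed, take the product of $r$, of a translate of $S_j$, and of a cut-off function on the last two factors that equals $1$ near $\supp\chi$. It is enough to prove b) for one such summand $f_j$. After rescaling $G$ and $G'$, we may assume that $f_j\leq1$.

Let $\eps>0$. Since $G-G'$ has integral zero, it is a sum of partial derivatives of compactly supported functions, hence a sum of Poisson brackets. Replacing the brackets by difference quotients, we find finitely many functions $a_\nu,b_\nu$ on $B'$ such that
$$
\Big|G-G'-\sum_\nu(a_\nu\circ\exp b_\nu-a_\nu)\Big|<\eps.
$$
For an integer $L$, let $p\in\cg(B')$ be the product of the path $G'/L$ and of the pairs of paths $(a_\nu\circ\exp b_\nu)/L$, $-a_\nu/L$. The Hamiltonian of $p$ differs from $G/L$ by at most $\eps/L+O(L^{-2})$. By lemma \ref{le:basic}.c), we can fix $L$ so that $d(G,p^L)\leq3\eps$. Applying (T1) with the function $f_j$, we get $d(f_j\otimes G,\hat p^L)\leq3\eps$.

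Let $f_j'$ be equal to $1$ near $\supp f_j$, with support so close to $\supp f_j$ that it is still displaced. Then
$$
f_j\otimes(a_\nu\circ\exp b_\nu)=(f_j\otimes a_\nu)\circ\exp(f'_j\otimes b_\nu).
$$
Apply lemma \ref{le:basic}.e), after cutting off the displacing function near $\partial B'$. It shows that $d(\hat p,f_j\otimes G'/L)\to0$ as $j\to\infty$. Since $L$ is fixed, $\limsup_jd(f_j\otimes G,f_j\otimes G')\leq3\eps$.
\end{proof}

\begin{prop}\label{prop:conc}
Let $U=B\times B'$ be a product of two unit balls of sufficiently large even dimensions, and let $U_i:=2^{-i}U$. For any sequence $\eps_i>0$, there are functions $\Phi_i\geq0$, compactly supported in $U_i$, such that
$$
\int\Phi_i=1\qquad\text{and}\qquad d(\Phi_i,\Phi_{i+1})<\eps_i\ \text{ in }\cg(U_i).
$$
\end{prop}
\begin{proof}
Let $(F^i_j)_j$ and $(G^i_j)_j$ be given by lemma \ref{le:thin} for $2^{-i}B$ and $2^{-i}B'$. Consider the chain
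$$
F^i_j\otimes G^i_j,\quad F^i_p\otimes G^i_j,\quad F^i_p\otimes G^{i+1}_l,\quad F^i_j\otimes G^{i+1}_l,
$$
$$
F^i_j\otimes G^{i+1}_p,\quad F^{i+1}_l\otimes G^{i+1}_p,\quad F^{i+1}_l\otimes G^{i+1}_l.
$$
As $p\to\infty$, the lengths of the second and fifth steps tend to $0$ by b). The other steps are controlled by a). So the distance between the two ends is at most $C_i(2^{-j/4}+2^{-l/4})$, with $C_i$ independent of $j$ and $l$. Take $\Phi_i:=F^i_{j_i}\otimes G^i_{j_i}$, with the $j_i$ large enough.
\end{proof}

\section{Symplectic homeomorphisms and Stokes' formula}\label{sec:appl}

\subsection{Transporting volume along a tube}

We use coordinates $(x,t,v)$ on $\R^{2n}=\R^{2n-2}\times\R^2$, with the form $\Omega_0=\om+dt\wedge dv$. A bound on $d$ does not directly provide a small Hamiltonian. It provides the following substitute for a small suspension.

\begin{lemma}\label{le:conc}
Let $U\subset\R^{2n-2}$ be bounded, convex and open, and let $g\in\cg(U)$ satisfy $d(g,\id)<a^2/6$. Then there is a symplectic diffeomorphism of $\R^{2n}$ that is the identity near $\{t\leq0\}$ and for $x\notin U$, equals $g_1\times\id$ near $\{t\geq a\}$, commutes with $v\mapsto v+a$, and changes $v$ by at most $2a$.
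\end{lemma}
\begin{proof}
Choose deformations from $\id$ to $g$ and from $g$ to $\id$, with generators larger than $-a^2/6$. Run them alternately, each during a time $a/2$ and with speed at most $3/a$. We get an $a$-periodic family $\gamma_v\in\cg(U)$, equal to $\id$ for $v$ near $0$ and to $g$ for $v$ near $a/2$. Its generator $K_\lambda(x,v)$ is larger than $-a/2$. Let $\beta(t)$ be equal to $0$ near $(-\infty,0]$ and to $1$ near $[a,\infty)$, with $0\leq\beta'\leq2/a$. The forms
$$
\Omega_\lambda:=\Omega_0+d\big(\beta(t)K_\lambda\,dv\big),\qquad\lambda\in[0,1],
$$
satisfy $\Omega_\lambda^n=(1+\beta'K_\lambda)\,\Omega_0^n$, so they are symplectic.

We identify $\Omega_1$ with $\Omega_0$ in two ways. The families $\gamma^0_v:=\gamma_v$ and $\gamma^1_v:=\gamma_vg^{-1}$ have the same generator. For $\nu=0,1$, put
$$
\Psi^\nu_\lambda(x,t,v):=\big((\gamma^\nu_v)_{\lambda\beta(t)}(x),t,v\big).
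$$
The map $(x,v)\mapsto(\gamma^\nu_v)_\lambda^{-1}(x)$ pulls $\om$ back to $\om+dK_\lambda\wedge dv$. Hence $(\Psi^\nu_\lambda)^*\Omega_\lambda=\Omega_0$ near $\{t\geq a\}$. The same equality holds near $\{t\leq0\}$, for $x$ outside a compact subset of $U$, for $v$ near $\nu a/2+a\Z$, and for $\lambda=0$. So these forms differ from $\Omega_0$ only on compact subsets of the boxes
$$
U\times(0,a)\times(c,c+a),\qquad c\in\nu a/2+a\Z.
$$
The boxes have $H^2_c=0$. Moser's argument gives an $a$-periodic diffeomorphism $\mu^\nu$, supported in the boxes and preserving each of them, such that $(\Psi^\nu_1\mu^\nu)^*\Omega_1=\Omega_0$. The map $(\Psi^1_1\mu^1)^{-1}\Psi^0_1\mu^0$ has the required properties.
\end{proof}

\paragraph{Proof of theorem \ref{thm:pump}:} Let $U\subset\R^{2n-2}$ be as in proposition \ref{prop:conc}. Let $a_i:=2^{-i-c}$ for $i\geq0$, where the integer $c>0$ is so large that $2\vol(U)\sum a_i^2<1$. Take the functions $\Phi_i$ given by that proposition for $\eps_i=a_i^2/6$, and put $\phi_i:=\exp\Phi_i$ and $t_i:=-\sum_{l\geq i}a_l$.

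Apply lemma \ref{le:conc} in $U_i$ to the path $\Phi_{i+1}\Phi_i^{-1}$, and translate the result in the variable $t$. We get a map $\Theta_i$ that interpolates between the identity and $\phi_{i+1}\phi_i^{-1}\times\id$ across the slab $\{t_i\leq t\leq t_{i+1}\}$. Let $\beta(t)$ increase from $0$ to $1$ inside $(t_0-1,t_0)$. Define
$$
\Theta:=\left\{\begin{array}{ll}
\exp\big(\beta(t)\Phi_0(x)\big)&\text{if }t\leq t_0,\\
\Theta_i\circ(\phi_i\times\id)&\text{if }t_i\leq t\leq t_{i+1},\\
\id&\text{if }t\geq0.
\end{array}\right.
$$
This map preserves each slab and equals $\phi_i\times\id$ near $\{t=t_i\}$. On the $i$-th slab, it is the identity for $x\notin U_i$, and its displacement tends to $0$ as $i\to\infty$. So $\Theta$ is a homeomorphism, and a symplectic diffeomorphism away from the axis $\{x=0,\,t=0\}$. It is supported in a tube and commutes with $v\mapsto v+1$. It is the uniform limit of the symplectic diffeomorphisms that are equal to $\Theta$ for $t\leq t_i$ and to $\phi_i\times\id$ for $t\geq t_i$.

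On $\{t\leq t_0\}$, the map $\Theta$ decreases $v$ by $\beta'(t)\Phi_0(x)$. This region contributes $-\int\Phi_0=-1$ to the flux. The $i$-th slab contributes at most $2a_i^2\vol(U)$ in absolute value. Hence $\flux\Theta\neq0$.\qed

\subsection{Changing the volume of a manifold}\label{sec:surgery}

By rescaling $\Theta$, and inverting it if necessary, we may assume that it is supported in $(-\frac12,\frac12)^{2n-1}\times\R$, that it moves points by less than $\frac12$, and that its flux is any prescribed number $\eta$ with $0<|\eta|\leq\eta_0$, for some $\eta_0>0$. Since $\Theta$ preserves volume, its flux through every hyperplane $\{v=r\}$ is $\eta$.

Let $Q_r:=[-r,r]^{2n}$. The tube meets the complement of $\mathring Q_1$ in two components. Let $f$ be equal to $\Theta$ on the upper component, and to the identity on the rest of this complement. For $r\geq1$, the sphere $f(\partial Q_r)$ bounds a compact region $D_r$, and
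\begin{equation}\label{eq:vol}
\vol D_r=\vol Q_r+\eta.
\end{equation}
The map $f$ is a locally symplectic homeomorphism from the shell $A:=\mathring Q_3\setminus Q_1$ onto $A':=\mathring D_3\setminus D_1$. It is smooth outside the part $\ell$ of the upper half-axis that lies in $A$.

\paragraph{Proof of theorem \ref{thm:main}, a) and c):} Suppose that a Darboux chart of $M$ contains $Q_3$. Then
$$
M':=(M\setminus Q_1)\cup_f\mathring D_3=(M\setminus\mathring Q_2)\cup D_2
$$
is a closed topological symplectic manifold of volume $\vol M+\eta$. The boundary of $D_2$ is a bicollared sphere, so $D_2$ is a closed ball \cite{Br}. By coning, we get a homeomorphism $M\to M'$ that is the identity outside $Q_2$.

The two open sets $M\setminus\big(Q_1\cup(\ell\cap Q_2)\big)$ and $\mathring D_3\setminus f(\ell\setminus\mathring Q_2)$ cover $M'$, except for the point $\ell\cap\partial Q_2$. They overlap in $A\setminus\ell$, where $f$ is a symplectic diffeomorphism. So $M'$ is smooth outside one point. Its form equals $\om$ outside a ball, so its class is $[\om]$.

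This construction can be rescaled to any Darboux cube. It applies equally in the smooth part of a manifold that already has finitely many singular points. Perform it in finitely many disjoint cubes that fill half of the volume. The volume is then multiplied by any prescribed factor in a fixed neighbourhood of $1$, and the class is unchanged. Finitely many repetitions reach any $V>0$, which proves a).

For c), take $V>\vol(M,\om)$. The smooth part then contains finitely many disjoint closed symplectic balls whose total volume is exactly $\vol(M,\om)$. Blowing up a ball decreases the number $\frac1{n!}[\om]^n$ by the volume of this ball. After blowing up all of them, this number is zero.\qed

\subsection{Non-smoothability}

It remains to see that no other choice of smooth charts can change the class. The rigidity we need comes from Viterbo's spectral invariant $c_+$ on $\Ham_c(\R^{2N})$, see \cite{Vi} and \cite[Chapter 5]{HZ}. It satisfies $c_+(\phi\psi)\leq c_+(\phi)+c_+(\psi)$, and it is $\cc^0$-continuous on the maps supported in a fixed compact set. The number $c_+(\phi)$ belongs to the action spectrum of $\phi$, which is nowhere dense. For a $\cc^2$-small radial bump function $F$ of the appropriate sign, $c_+(\exp sF)=s\max|F|$ for $s\in[0,1]$. Up to a sign convention, the action of a fixed point of $\phi$ is the value at this point of the compactly supported primitive of $\phi^*\Lambda-\Lambda$.

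\begin{lemma}\label{le:action}
Let $\Xi_i\in\Ham_c(\R^{2N})$ be supported in a fixed compact set and converge uniformly to the identity. Assume that $\Xi_i$ is the identity on a fixed ball, whose points have action $A_i$. Then $A_i\to0$.
\end{lemma}
\begin{proof}
Take $F$ as above, supported in this ball and with only one non-zero critical value. By the triangle inequality, the continuous functions $s\mapsto c_+(\Xi_i\exp sF)$ converge uniformly to $s\max|F|$. For large $i$ they are not constant, so they take a value outside the spectrum of $\Xi_i$, at some $s_i$. The only other point in the spectrum of $\Xi_i\exp s_iF$ is $A_i+s_i\max|F|$. Hence $A_i\to0$.
\end{proof}

\begin{prop}\label{prop:class}
If $f:(X,\om)\to(X',\om')$ is a locally symplectic homeomorphism between smooth symplectic manifolds, then $f^*[\om']=[\om]$.
\end{prop}
\begin{proof}
We work with sequences and omit their index. A {\it small pair} $(\psi,\sigma)$ on a contractible open set $O$ consists of two sequences. The first is a sequence of symplectic embeddings $\psi$, defined on open sets that exhaust $O$, which converges to the identity on compact sets. The second is a sequence of primitives $\sigma$ of $\psi^*\Lambda-\Lambda$, taken modulo sequences of functions that tend to $0$ on compact sets. This notion does not depend on the primitive $\Lambda$ of $\om$, because adding $dg$ to $\Lambda$ adds $g\circ\psi-g$ to $\sigma$. Small pairs form a group, with product $(\psi\psi',\sigma\circ\psi'+\sigma')$.

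\medskip
\noindent{\bf Step 1: a cocycle.} Choose a good cover $(O_a)$ of $X$ by bounded Darboux charts, on each of which $f$ is a limit of symplectic embeddings $f_a$. The inverses $f_a^{-1}$ converge to $f^{-1}$ on compact sets \cite{BO16}. Let $\Lambda_a$, $\Lambda'_a$ be primitives of $\om$, $\om'$ on $O_a$, $f(O_a)$, and write
$$
\Lambda_b-\Lambda_a=dg_{ab},\qquad\Lambda'_b-\Lambda'_a=dg'_{ab},\qquad f_a^*\Lambda'_a-\Lambda_a=ds_a.
$$
The \v Cech coboundary $\kappa_{abc}$ of $g_{ab}-g'_{ab}\circ f$ is constant, and represents $[\om]-f^*[\om']$ up to sign. On $O_a\cap O_b$, a direct computation with the primitive $\Lambda_a$ shows that
$$
\psi_{ab}:=f_a^{-1}f_b,\qquad\sigma_{ab}:=s_b-s_a\circ\psi_{ab}+g_{ab}-g'_{ab}\circ f_b
$$
define a small pair $x_{ab}$. On triple intersections, the functions $s_a$ cancel and
\begin{equation}\label{eq:cocycle}
x_{ac}^{-1}\,x_{ab}\,x_{bc}=(\id,\kappa_{abc}).
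\end{equation}
Let $\sum\eps_\Delta\Delta$ be a finite $2$-cycle in the nerve of the cover, with ordered simplices and $\eps_\Delta=\pm1$ (repetitions are allowed). We must show that $\sum\eps_\Delta\kappa_\Delta=0$.

\medskip
\noindent{\bf Step 2: cutting off.} Let $O_\Delta$ and $O_e$ be the intersections that correspond to the triangles and the edges of this cycle. Choose base points $p_\Delta\in O_\Delta$ and $p_e\in O_e$. They define a point $p$ of the contractible bounded domain
$$
W:=\prod_\Delta O_\Delta\times\prod_eO_e\subset\R^{2N}.
$$
Let $e$ be an edge of $\Delta$. We claim that there is a small pair on $W$ that is given near $p$ by $x_e$ on the factor $O_\Delta$, by $x_e^{-1}$ on the factor $O_e$, and by the trivial pair on the other factors, and that consists of Hamiltonian diffeomorphisms supported in a fixed compact set, with their compactly supported primitives.

Choose a symplectic germ $\theta:(O_e,p_e)\to(O_\Delta,p_\Delta)$. Choose $\rho\in\Ham_c(W)$ that is given near $p$ by $(y,z)\mapsto(\theta z,y)$ on $O_\Delta\times O_e$, and by the identity on the other factors. Let $(\Psi,\sigma)$ be the small pair on $W$ given by $x_e^{-1}$ on the factor $O_e$ alone. For large indices,
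$$
\Xi:=\rho^{-1}\circ(\Psi^{-1}\rho\Psi)
$$
is a Hamiltonian diffeomorphism supported in a fixed compact set. It converges to the identity, and near $p$ it is $(y,z)\mapsto(\psi_ey,\psi_e^{-1}z)$. Let $w$ be the compactly supported primitive of $\rho^*\Lambda-\Lambda$. Then the compactly supported primitive of $\Xi^*\Lambda-\Lambda$ is
$$
\big(\sigma-\sigma\circ\Psi^{-1}\rho\Psi\big)+\big(w\circ\Psi-w\circ\Xi\big).
$$
The second term tends to $0$. Near $p$, the first one is $\sigma_e(y)-\sigma_e(\psi_e^{-1}z)$. This proves the claim.

\medskip
\noindent{\bf Step 3: conclusion.} Compose these pairs and their inverses so as to spell, on each factor $O_\Delta$, the word \eqref{eq:cocycle} raised to the power $\eps_\Delta$. On the factor $O_e$, only powers of $x_e$ occur, and their total exponent is zero because we started from a cycle. So the composition is the identity on a fixed ball around $p$, and its compactly supported primitive converges there to $\sum\eps_\Delta\kappa_\Delta$. By lemma \ref{le:action}, this number is zero.
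\end{proof}

\paragraph{Proof of theorem \ref{thm:main}, b):} Suppose that the structure of volume $V$ admits a locally symplectic homeomorphism $f$ onto a smooth symplectic manifold $(M',\om')$. By proposition \ref{prop:class}, $f^*[\om']=[\om]$ outside a finite set, hence on $M$. Since $f$ preserves volume,
$$
n!\,V=\langle[\om']^n,[M']\rangle=\big|\langle[\om]^n,[M]\rangle\big|=\int_M\om^n.
$$
This proves b).\qed

\subsection{Local and global symplectic homeomorphisms}

\paragraph{Proof of theorem \ref{thm:local}:} For a), take the map $f:A\to A'$ of section \ref{sec:surgery}, with $\eta>0$. A smooth sphere $Y^{2n-1}\subset\R^{2n}$ encloses the volume $\frac1{n!}|\int_Y\Lambda\wedge\om^{n-1}|$. This number is preserved by every symplectic embedding of a neighbourhood of $Y$. Choose $Y\subset A$ that surrounds $Q_1$ and encloses a volume smaller than $\vol Q_1+\eta$. A symplectomorphism $A\to A'$ would take $Y$ to a sphere that is homologically non-trivial in $A'$, and therefore encloses $D_1$. This contradicts \eqref{eq:vol}.

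For b), rescale the map of theorem \ref{thm:pump} by the inverse of a large integer. It induces a locally symplectic homeomorphism $\Theta$ of $\R^{2n}/\Z^{2n}$, supported in a thin solid torus. Suppose that symplectic diffeomorphisms $\psi_i$ converge uniformly to $\Theta$. The areas swept by loops under the geodesic homotopy from $\id$ to $\psi_i$ define a class $\xi_i\in H^1(\R^{2n}/\Z^{2n};\R)$.

This homotopy gives a map from $\R^{2n}/\Z^{2n}\times S^1$ to the mapping torus of $\psi_i$, under which the closed form induced by $\om$ pulls back to the class $[\om]+[ds]\cup\xi_i$. Taking $n$-th powers, we see that the volume swept by the torus $\{v=0\}$ is, up to sign, the value of $\xi_i$ on a circle in the $t$-direction. This value therefore converges to $\pm\flux\Theta\neq0$.

Now choose a linear Lagrangian torus $L$ that contains the $t$-direction and misses the support of $\Theta$. The embeddings $\psi_{i|L}$ converge to the inclusion. In a neighbourhood of $L$ identified with an open subset of $T^*L$, their Liouville classes are $\pm\xi_{i|L}$. By the theorem of Benci and Sikorav \cite{Si}, a Lagrangian embedding of the $n$-torus $L$ into $L\times O\subset T^*L$ that is homotopic to the zero section has its Liouville class in $O$. Hence $\xi_{i|L}\to0$, a contradiction.\qed

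{\footnotesize
\begin{thebibliography}{BHS21}
\bibitem[Ba]{Ba} A. Banyaga. Sur la structure du groupe des diff\'eomorphismes qui pr\'eservent une forme symplectique. {\it Comment. Math. Helv.} 53 (1978).
\bibitem[Br]{Br} M. Brown. A proof of the generalized Schoenflies theorem. {\it Bull. Amer. Math. Soc.} 66 (1960).
\bibitem[BHS18]{BHS18} L. Buhovsky, V. Humili\`ere and S. Seyfaddini. A $C^0$ counterexample to the Arnold conjecture. {\it Invent. Math.} 213 (2018).
\bibitem[BHS21]{BHS21} L. Buhovsky, V. Humili\`ere and S. Seyfaddini. The action spectrum and $C^0$ symplectic topology. {\it Math. Ann.} 380 (2021).
\bibitem[BO16]{BO16} L. Buhovsky and E. Opshtein. Some quantitative results in $\cc^0$ symplectic geometry. {\it Invent. Math.} 205 (2016).
\bibitem[BO22]{BO22} L. Buhovsky and E. Opshtein. Quantitative $h$-principle in symplectic geometry. {\it J. Fixed Point Theory Appl.} 24 (2022).
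\bibitem[CZ]{CZ} D. Cristofaro-Gardiner and B. Zhang. Topological symplectic manifolds and bi-Lipschitz structures. arXiv:2603.07731.
\bibitem[ES]{ES} O. Edtmair and S. Seyfaddini. A universal extension of helicity to topological flows. arXiv:2508.10609.
\bibitem[EP93]{EP93} Y. Eliashberg and L. Polterovich. Bi-invariant metrics on the group of Hamiltonian diffeomorphisms. {\it Internat. J. Math.} 4 (1993).
\bibitem[EP00]{EP00} Y. Eliashberg and L. Polterovich. Partially ordered groups and geometry of contact transformations. {\it Geom. Funct. Anal.} 10 (2000).
\bibitem[HZ]{HZ} H. Hofer and E. Zehnder. {\it Symplectic invariants and Hamiltonian dynamics.} Birkh\"auser, 1994.
\bibitem[Hu]{Hu} V. Humili\`ere. {\it G\'eom\'etrie symplectique $C^0$ et s\'electeurs d'action.} Habilitation, Universit\'e Pierre et Marie Curie, 2017.
\bibitem[HLS]{HLS} V. Humili\`ere, R. Leclercq and S. Seyfaddini. Coisotropic rigidity and $C^0$-symplectic geometry. {\it Duke Math. J.} 164 (2015).
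\bibitem[Jo]{Jo} D. Joksimovi\'c. No symplectic-Lipschitz structures on $S^{2n\geq4}$. arXiv:2106.04290.
\bibitem[Mc]{Mc} D. McDuff. Geometric variants of the Hofer norm. {\it J. Symplectic Geom.} 1 (2002).
\bibitem[OAI]{OAI} OpenAI. Symplectic ball packings in higher dimensions. Preprint, 2026, github.com/openai/math.
\bibitem[Po]{Po} L. Polterovich. {\it The geometry of the group of symplectic diffeomorphisms.} Birkh\"auser, 2001.
\bibitem[Si]{Si} J.-C. Sikorav. Rigidit\'e symplectique dans le cotangent de $T^n$. {\it Duke Math. J.} 59 (1989).
\bibitem[Vi]{Vi} C. Viterbo. Symplectic topology as the geometry of generating functions. {\it Math. Ann.} 292 (1992).
\end{thebibliography}
}

\end{document}
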